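\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\proof}{\noindent {\bf Proof.} }
\newcommand{\qed}{\quad $\Box$ \medskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\bdd}{\partial}
\newcommand{\Int}{{\rm Int}\,}
\newcommand{\ind}{{\rm ind}}
\newcommand{\e}{\epsilon}

\begin{document}
\title{Essential surfaces and non-integral\\ surgery on hyperbolic knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\footnotetext[1]{Mathematics subject classification: {\em Primary 57K10, 57K30.}}
\footnotetext[2]{Keywords and phrases: Dehn surgery, boundary slopes, intersection graphs, closed braids}

\begin{abstract}
We show that an essential surface $S$ with boundary slope $p/q$ in the exterior of any hyperbolic knot in $S^3$ satisfies $q|\bdd S|\le -2\chi(S)$. The inequality is sharp. It extends to all genera the theorems of Gordon and Luecke that reducible surgeries are integral and toroidal surgeries are integral or half-integral.
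\end{abstract}

\section{Introduction}

Non-integral surgery on a hyperbolic knot very rarely creates a simple essential surface. For arborescent knots this is now understood in detail. Wu [Wu] used immersed tori to exclude Seifert fibered surgeries on most Montesinos knots, and the list of exceptional surgeries was completed in [Me, IMa]. These results depend on the tangle decompositions of the knots.

For an arbitrary hyperbolic knot $K$ there are two sharp theorems, both due to Gordon and Luecke. Let $K(p/q)$ be the result of $p/q$ surgery, where $p,q$ are coprime and $q\ge1$. If $K(p/q)$ contains an essential sphere then $q=1$ [GL1], and if it contains an essential torus then $q\le2$ [GL3]. We will show that these are the first two cases of one inequality, which holds for every essential surface in the exterior $E(K)$.

\begin{thm}
Let $K$ be a hyperbolic knot in $S^3$, and let $S$ be an essential surface in $E(K)$ with boundary slope $p/q$. Then
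$$ q\,|\bdd S|\ \le\ -2\chi(S). $$
\end{thm}

Equality holds for the twice punctured tori of half-integral slope in the exteriors of the Eudave-Mu\~noz knots [EM].

\begin{cor}
Let $K$ be a hyperbolic knot in $S^3$.

(1) If $E(K)$ contains a connected orientable essential surface of genus $g$ with $m>0$ boundary components of slope $p/q$, then $(q-2)m\le 4(g-1)$. Thus the slope is integral or half-integral if $m>4g-4$, and $q\le 2g$ if $g\ge1$.

(2) If $q\ge3$, then any closed orientable incompressible surface of genus $g\ge1$ in $K(p/q)$ can be isotoped to meet the core of the surgery at most $4(g-1)/(q-2)$ times. If $q>2g$ it can be isotoped into $E(K)$.
\end{cor}

Apart from genus $0$ and $1$, Theorem 1.1 was known under extra hypotheses on the knot. Ichihara and Mizushima [IMi] treated Montesinos knots, and Ichihara [Ic] obtained the same inequality when $E(K)$ has an essential lamination with meridional degeneracy slope. For all hyperbolic knots there are weaker linear bounds [To, HRW]; the length and area estimates of [Ag, CM] give $q|\bdd S|<-11\chi(S)$. For Corollary 1.2(2), compare the appendix of [BGL], which records the bound $36(g-1)/(q-3)$ for $q\ge 4$. Our surfaces are embedded, so the theorem does not settle the conjecture that Seifert fibered surgeries on hyperbolic knots are integral.

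The proof of Theorem 1.1 does not use the two theorems it generalizes, and it involves no Scharlemann cycles. Its first half is combinatorial, and shows that the inequality can fail only if the braid index of $K$ equals its bridge number. Section 2 sets up the intersection graph of $S$ with a thin sphere. Section 3 reworks the types and derivatives of [GL2] so as to get an estimate in each face of a subgraph. Section 4 turns this estimate into the inequality by ordering the vertices, and Section 5 shows that the ordering breaks down only for closed braids. The second half is dynamical. In Section 6 a fixed point of the braid produces a Hopf link or a theta graph meeting $S$ at most $-\chi(S)$ times. Section 7 proves a sutured manifold inequality for its complement, and Section 8 puts the two halves together.

\section{Preliminaries}

An orientable properly embedded surface is {\it essential\/} if it is incompressible, $\bdd$-incompressible, and has no sphere or boundary parallel component. A nonorientable surface is essential if the frontier of its regular neighborhood is. It is enough to prove Theorem 1.1 for connected orientable surfaces with nonempty boundary. Fix such a surface $S$, orient $S$ and $K$, and put
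$$ n=q|\bdd S|,\qquad h=-\chi(S)>0 .$$
Our goal is $n\le 2h$. We assume that $\bdd S$ is transverse to the meridians of $N(K)$, so each of its components runs monotonically $q$ times along $K$. Recall that no essential arc on $S$ is homotopic rel endpoints into $\bdd E(K)$; see [Wu, Lemma 4.1]. Let $b$ be the bridge number of $K$.

\begin{lemma}
There is a sphere $Q$ in $S^3$, transverse to $S$, such that

(1) $Q\cap N(K)$ consists of $\ell$ meridian disks, $0<\ell\le 2b$, each meeting $\bdd S$ in $n$ points;

(2) each arc of $Q\cap S$ is essential on $S$, and no circle of $Q\cap S$ bounds a disk on $S$.
\end{lemma}

\proof Put $K$ in thin position. By Gabai's lemma ([Ga2, Section 4], [GL2, Section 1]), after an isotopy of $S$ some level sphere meets $K$, meets $\bdd S$ minimally, and meets $S$ in no inessential arc. If it meets $K$ in $\ell$ points, then the width of $K$ is at least $2+4+\dots+\ell+\dots+4+2=\ell^2/2$. A minimal bridge position has width $2b^2$, so $\ell\le 2b$. If some circle of intersection bounds a disk on $S$, surger the sphere along an innermost such disk and keep a resulting sphere that meets $K$. Repeating this gives $Q$. \qed

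By (2), no arc or circle of $Q\cap S$ is trivial on the planar surface $Q\cap E(K)$ either.

The disks of $Q\cap N(K)$ are the {\it vertices}. They cut $K$ into $\ell$ {\it strands}. The {\it sign\/} $s(v)=\pm$ of a vertex is the direction in which $K$ crosses $Q$ there. The arcs of $Q\cap S$ are the {\it edges}, and their endpoints are the {\it ends}. An end $x$ inherits the sign $s(x)$ of its vertex. Put $\e(x)=+$ or $-$ according as $\bdd S$ runs with or against $K$ at $x$. The parity rule [CGLS] says that an edge with ends $x,y$ satisfies
$$ \e(x)s(x)=-\e(y)s(y). \eqno(2.1)$$
The edge is {\it even\/} if $s(x)=s(y)$, or equivalently $\e(x)\neq\e(y)$. Otherwise it is {\it odd}.

Let $G$ be the set of all edges. For a set $L$ of vertices, let $G(L)$ be the set of edges with at least one end at $L$, and $\Lambda(L)$ the set of edges with both ends at $L$. We also regard $\Lambda(L)$ as a graph on $Q$ with vertex set $L$. The arcs into which $L$ cuts $K$ are the {\it $L$-intervals}.

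Faces will always lie on $S$. The {\it faces\/} of $\Gamma\subset G$ are the components of $S$ cut along $\Gamma$. The boundary of a face $\Phi$ consists of {\it sides}, which are copies of edges, and {\it corners}, which are arcs or circles of $\bdd S$. If $\Phi$ has $k(\Phi)$ sides, put $\ind(\Phi)=k(\Phi)-2\chi(\Phi)$. Then
$$ \sum_\Phi \ind(\Phi)=2h. \eqno(2.2)$$
A disk face has at least two sides, and it is a {\it bigon\/} if it has exactly two.

Suppose all edges of $\Gamma$ are even. Then $\e$ changes along every side, so $k(\Phi)$ is even. If $\Phi$ is a bigon, its two corners run in the same direction along $K$ from one side to the other. Any edge of $G$ inside the bigon joins the two corners, because it is essential, and hence is also even.

\section{Types and their derivatives}

Following [GL2], a {\it type\/} is a function $\tau$ from the strands to $\{+,-\}$. Think of it as the slope of a height function on $K$. A strand {\it rises from\/} its endpoint $v$ if it begins at $v$ and has sign $+$, or finishes at $v$ and has sign $-$. The vertex $v$ is a {\it valley\/} if both adjacent strands rise from it, and a {\it peak\/} if neither does. Peaks and valleys are called {\it switches}. They alternate along $K$.

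The product $\e\tau$ is a function on $\bdd S$, defined away from the ends. A face is {\it coherent\/} if $\e\tau$ is constant on the union of its corners.

\begin{defn}{\rm
A type is {\it free on\/} $\Gamma\subset G$ if no disk face of $\Gamma$ is coherent. It is {\it admissible\/} if it is nonconstant and free on $G(L)$, where $L$ is its set of switches.}
\end{defn}

If $\tau$ is free on $\Gamma$ then so is $-\tau$. Also $\tau$ is free on every subset of $\Gamma$, since edges cut a coherent disk into coherent disks.

\begin{lemma}
For any vertex $v$ there are two types free on $G$, one of which has a switch at $v$ while the other does not.
\end{lemma}

\proof This is the homological argument of [GL2]. The group $H_1(Q\cup N(K))$ is free abelian on the strands. Let $\mathcal A$ be the set of classes $\pm[\bdd\Phi]$, where $\Phi$ is a disk face of $G$ that is coherent for some type. There is no cancellation in such a class $a$, so $\sum|a_i|\ge2$. If no type is free on $G$, then for each $x\in\mathbb R^\ell$ some $a\in\mathcal A$ has $a_ix_i\ge0$ for all $i$. By Parry's theorem [Pa], these two properties imply that $\mathbb Z^\ell/\langle\mathcal A_0\rangle$ has torsion for some $\mathcal A_0\subset\mathcal A$. By Lemma 2.1(2) the interiors of the disk faces miss $Q$. So this group is the first homology of a compact polyhedron in $S^3$, contrary to Alexander duality.

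Thus some type is free on $G$. Each disk face lies on one side of $Q$, so the type remains free if we change it on all strands on one side of $Q$. This exchanges switches and non-switches. \qed

Travel around the boundary of a face. Call a change of $\e\tau$ from $-$ to $+$ a {\it dip}, and the opposite change a {\it hump}. A disk face that is not coherent has at least one of each. In the interior of a corner, dips occur exactly at valleys and humps at peaks. Along a side with ends $x,y$, there is a dip exactly when the strands under the two adjacent corners rise from $x$ and from $y$, and a hump exactly when neither does.

Let $\tau$ be nonconstant, and let $L$ be a set of vertices containing all peaks. Each $L$-interval has a unique {\it bottom}, the vertex in it before which $\tau$ is $-$ and after which $\tau$ is $+$. The bottom may be an endpoint. Given a function $\theta$ from the vertices to $\{+,-\}$, define the {\it derivative\/} $\tau'$ with respect to $(L,\theta)$ to be the type equal to $\theta(v)s(v)$ on each $L$-interval, where $v$ is its bottom. An edge is {\it balanced\/} if $\theta$ agrees at its two ends. When $L$ is the set of peaks and $\theta$ is constant, this is the derivative of [GL2].

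\begin{lemma}
Suppose $\tau$ is free on $\Gamma$, every edge with an end at a valley is in $\Gamma$, and every edge with both ends at valleys is balanced. Let $\Gamma'\subset\Gamma$ be such that each of its edges either has an end at a peak, or is balanced and has both ends at $L$. Then $\tau'$ is free on $\Gamma'$.
\end{lemma}

\proof Suppose a disk face $\Phi$ of $\Gamma'$ is coherent for $\tau'$. Dips will refer to $\tau$.

There is no dip along a side of $\Phi$. For if there were, neither end $x,y$ of that side would be at a peak, so the side would be balanced with both ends at $L$. The adjacent corners would start along $L$-intervals with bottoms $x$ and $y$. By (2.1), $\e\tau'$ would take opposite values on them.

Let $j$ edges of $\Gamma$ lie inside $\Phi$. They cut it into $j+1$ disks, each of which has a dip. These dips occur along sides, because all ends at valleys belong to $\Gamma$. Hence one of the $j$ edges has a dip on both of its sides. Its ends $x,y$ are then at valleys, so it is balanced. But $\tau'=\theta(v)s(v)$ on both strands at a valley $v$. By (2.1) again, $\e\tau'$ takes opposite values near $x$ and $y$, a contradiction. \qed

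\begin{lemma}
If $\tau$ is admissible, there is an admissible type whose switches are among those of $\tau$, whose peaks all have the same sign, and whose valleys all have the same sign. If $\tau$ has an even period, the new type can be taken to have that period too.
\end{lemma}

\proof If there are valleys of both signs, let $L$ be the set of peaks and apply Lemma 3.3 with $\theta=+$ and $\Gamma'=G(L)$. The derivative is nonconstant and its switches lie in $L$, so it is admissible and has fewer switches. If there are peaks of both signs, do the same with $-\tau$. Both operations preserve even periods, and the process terminates. \qed

We will use the following two situations.

\medskip
(I) $A_1$ is a nonempty set of vertices of equal sign, the constant types are free on $G(A_1)$, and every even edge of $G(A_1)$ lies in $\Lambda(A_1)$. Put $r=1$.

(II) $A_1$ and $A_2$ are the peaks and the valleys of an admissible type, and each $A_i$ consists of vertices of equal sign. Put $r=2$.
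\medskip

In both cases put $Z=\bigcup A_i$ and $H=\bigcup\Lambda(A_i)$. All edges of $H$ are even. An end at $Z$ is {\it loose\/} if it is not an end of an edge of $H$.

\begin{lemma}
In (I) and (II), each face $\Phi$ of $H$ contains at most $\frac r2\,\ind(\Phi)$ loose ends.
\end{lemma}

\proof Use a constant type in (I) and the given type in (II). Let $e_1,\dots,e_j$ be the edges of $G(Z)$ inside $\Phi$, and let $u(e_i)\le2$ be the total number of dips and humps along the two sides of $e_i$. Each face $f$ of $G(Z)$ has at least $2\chi(f)$ dips and humps, all along sides. The Euler characteristics of those faces that lie in $\Phi$ add up to $\chi(\Phi)+j$. Therefore $k(\Phi)+\sum u(e_i)\ge 2\chi(\Phi)+2j$, that is,
$$ \sum\,(2-u(e_i))\le \ind(\Phi). $$

In (I) each $e_i$ is odd, has one loose end, and has $u(e_i)=0$. In (II), if one end of $e_i$ is at a valley, then $u(e_i)$ is the number of strands rising from the other end. This is $0$ at a peak and $1$ at a non-switch. The case of an end at a peak is symmetric. So in (II), $2-u(e_i)$ is the number of loose ends of $e_i$. \qed

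\section{Frames and rankings}

We would like to direct the edges of $H$ so that parallel edges point the same way and some vertices are sources and sinks. We do this by ordering the vertices. The idea of counting with the extreme points of such an order comes from the theory of one-relator groups; compare [DH] and the stackings of [LW].

\begin{defn}{\rm
A {\it frame\/} $(Z,H)$ consists of a nonempty set $Z$ of vertices and a set $H\subset\Lambda(Z)$ of even edges, such that no bigon of $H$ has an end at $Z$ in the interior of a corner.}
\end{defn}

Number the vertices of $Z$ cyclically along $K$. The sides of a bigon of $H$ then join $i$ to $j$ and $i+1$ to $j+1$, and its corners lie over the $Z$-intervals $[i,i+1]$ and $[j,j+1]$. We say that it {\it connects\/} these two intervals.

\begin{defn}{\rm
A {\it ranking\/} of a frame consists of a divisor $d$ of $|Z|$ and a total order on the residue classes of $Z$ mod $d$, such that for each bigon as above $i<j$ if and only if $i+1<j+1$. The classes are called {\it blocks}. The ranking is {\it stable\/} if any two $Z$-intervals that begin in the same block are connected by a chain of bigons, each with $i\equiv j$ mod $d$.}
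\end{defn}

Every frame has the trivial ranking $d=1$. If $V$ is a block of a stable ranking, then $\Lambda(V)$ is connected and the vertices of $V$ have the same sign.

\begin{lemma}
Every ranking can be refined to a stable ranking.
\end{lemma}

\proof The bigons with $i\equiv j$ mod $d$ generate an equivalence relation on the $Z$-intervals. Regard its classes as letters, ordered arbitrarily, and let $w_i$ be the letter of $[i,i+1]$. The least period $d'$ of this cyclic word is a multiple of $d$. If $d'=d$ the ranking is stable. Otherwise order the classes mod $d'$ inside each old block by the lexicographic order of the infinite words $w_iw_{i+1}\cdots$. A bigon with $i\equiv j$ mod $d$ has $w_i=w_j$, so this is a ranking. Repeat. \qed

\begin{defn}{\rm
A frame $(Z,H)$ is {\it decisive\/} if the following implication holds: if it has a ranking whose blocks are single vertices, and $G$ has no loop at a vertex of $Z$, then $n\le2h$.}
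\end{defn}

\begin{lemma}
The pairs $(Z,H)$ of (I) and (II) are decisive frames.
\end{lemma}

\proof A bigon has index $0$, so $(Z,H)$ is a frame by Lemma 3.5. Suppose it has a ranking by single vertices and there are no loops at $Z$. If the $A_i$ are single vertices then $H$ is empty, and Lemma 3.5 gives $rn\le rh$. So assume $|A_i|\ge2$.

Direct each edge of $H$ from its lower to its higher vertex. Let $v_i$ and $w_i$ be the least and greatest vertices of $A_i$. For fixed $i$, color all tails and all ends at $v_i$ black, and color all heads and all ends at $w_i$ white. This is consistent. The ends at $v_i$ and $w_i$ alternate along $\bdd S$, so the color changes at least $2n$ times along $\bdd S$. Let $c_i(\Phi)$ be the number of changes within the corners of a face $\Phi$ of $H$. By (2.2) it suffices to prove
$$ \sum_{i=1}^r c_i(\Phi)\le 2r\,\ind(\Phi). \eqno(4.1)$$

Put $k=k(\Phi)$, and let $t$ be the number of corners that run between a head and a tail. Each side runs between a head and a tail, so $t+k$ is even. Hence $t$ is even. Let $\delta_i$ be the number of loose ends at $v_i$ or $w_i$ in $\Phi$. Counting corner by corner, and using Lemma 3.5, we have
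$$ c_i(\Phi)\le t+2\delta_i,\qquad c_i(\Phi)\le k+\delta_i,\qquad \sum\delta_i\le \tfrac r2\,\ind(\Phi). $$

If $t<k$ then $t\le k-2\le\ind(\Phi)$, and the first estimate gives (4.1). This covers bigons, which have $t=0$ by the definition of a ranking. If $k\ge6$ or $\Phi$ is not a disk, then $k\le\frac32\ind(\Phi)$, and the second estimate gives (4.1).

There remains a disk with $t=k=4$. It has at most $r$ loose ends. A corner with more than one change of color would contain loose ends at both $v_i$ and $w_i$. When $r=2$ there would be a third loose end between these, since peaks and valleys alternate. This is too many, so $c_i(\Phi)=4=2\,\ind(\Phi)$. \qed

Let $V$ be a set of vertices with $\Lambda(V)$ connected. A {\it region\/} of $V$ is the set of vertices in one component of $Q-\Lambda(V)$, provided this set is nonempty. We call $V$ {\it separating\/} if it has more than one region. If $U$ is a region of $V$, every edge of $G(U)$ has both ends at $U\cup V$.

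\begin{lemma}
Let $V$ be a block of a stable ranking of a frame $(Z,H)$. Let $U\subset Z$ be a region of $V$ with $G(U)\subset H$. Then $(Z',\Lambda(Z'))$ is a decisive frame for some block $Z'\subset U$.
\end{lemma}

\proof The graphs of the blocks are connected and disjoint, so $U$ is a union of blocks. Reversing the order if necessary, we may assume that the least block $Z'$ of $U\cup V$ lies in $U$. Put $H'=\Lambda(Z')\subset H$. A bigon of $H'$ is a union of bigons of $H$, and the difference $j-i$ is the same for all their sides. So any edge inside it with an end at $Z'$ would belong to $H'$. Hence $(Z',H')$ is a frame.

Suppose it has a ranking by single vertices, with no loops at $Z'$, and let $v$ be its least vertex. Then $G(v)$ consists of $n$ even edges. We claim that it has no bigon $\Phi$. Either both sides of $\Phi$ join distinct blocks, and $\Phi$ is a union of bigons of $H$, or both lie in $H'$, and $\Phi$ is a union of bigons of $H'$. Use the numbering and ranking of $Z$ in the first case, and those of $Z'$ in the second. The lower ends of all the sides of these bigons lie on one corner of $\Phi$. That corner begins and finishes at $v$, so it runs all the way around $K$. Thus there is a fixed $a$ with $i<i+a$ for all $i$, which is absurd.

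It follows that each face of $G(v)$ satisfies $k(\Phi)\le2\,\ind(\Phi)$. Summing gives $2n\le4h$. \qed

\section{Reduction to closed braids}

The set of all vertices and the set of all even edges form a frame. Fix a stable ranking of it, and call its blocks {\it global blocks}. Their number $d$ is even, since signs alternate along $K$. A type is {\it periodic\/} if it has period $d$. A bigon with even sides is coherent unless the type agrees on the two strands it connects. Hence every type that is free on $G$ is periodic.

The next lemma moves a type into a prescribed region. It plays the role of the relative derivatives of [GL2].

\begin{lemma}
Let $U$ be a region of a global block $V$. Then there is a periodic type, possibly constant, which is free on $G(U)$ and has all its switches in $U$.
\end{lemma}

\proof Call a vertex {\it outer\/} if it is not in $U\cup V$. No edge joins $U$ to an outer vertex. Let $O(\tau)$ be the set of outer switches of $\tau$. Call $\tau$ {\it good\/} if it is periodic and free on $G(U\cup O(\tau))$, and {\it tame\/} if in addition it has no switch in $V$. Tame types exist by Lemma 3.2.

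Let $\tau$ be good and nonconstant, with no valley in $V$. Let $\theta$ be $+$ on $U\cup V$, and an arbitrary constant $\eta$ on the outer vertices. Let $O^+$ be the set of outer peaks, and let $\tau'$ be the derivative with respect to $(U\cup V\cup O^+,\theta)$. It is periodic because $U$ is a union of global blocks. Lemma 3.3, with $\Gamma'=G(U\cup O^+)$, shows that
$$ \tau' \text{ is good and } O(\tau')\subset O^+. \eqno(5.1)$$

Let $m$ be the least value of $|O(\tau)|$ among tame types. If $m=0$ we are done, so assume $m>0$. Choose $v\in V$, and let $z$ and $z'$ be the vertices of $U$ that precede and follow $v$ on $K$. By periodicity, all vertices between them other than $v$ are outer.

\medskip
{\sc Case 1.} $s(z)=s(z')$.

Take a tame type with $m$ outer switches. After changing its sign if necessary, it has an outer valley, so its derivative has fewer than $m$ outer switches. Now let $\tau$ minimize $|O(\tau)|$ among all good types. It is not tame, so we may assume that $V$ consists of peaks. By (5.1) and minimality it has no outer valley. Hence it rises from $z$ to $v$ and falls from $v$ to $z'$. The values of $\tau'$ on the two strands at $v$ are therefore $s(z)$ and $s(z')$. So $\tau'$ is tame with fewer than $m$ outer switches, a contradiction.

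\medskip
{\sc Case 2.} $s(z)\ne s(z')$.

Reversing orientations of $K$ and $Q$ if necessary, assume $s(z)=s(v)=+$ and $s(z')=-$. Call a tame type {\it extremal\/} if it has $m$ outer switches and is $+$ on the strands at $v$. Such a type $\tau$ exists. In forming $\tau'$, the interval beginning at $v$ has bottom $v$, and the interval finishing at $v$ has bottom $z$ or an outer valley. So we can choose $\eta$ to make $\tau'$ equal to $+$ on both. By (5.1), $\tau'$ is then extremal, and $\tau$ has no outer valley. In particular $\tau=+$ from $z$ to $v$.

Suppose $\tau$ has a peak $y$ between $v$ and $z'$. In forming $(-\tau)'$, the intervals $[z,v]$ and $[v,z']$ have bottoms $v$ and $y$. For suitable $\eta$ the result is tame and has no outer switch, contrary to $m>0$. So every extremal type is $+$ from $z$ to $z'$.

If $z'$ is not a peak of $\tau$, it is the bottom of the following interval, on which $\tau'=s(z')=-$. Then $z'$ is a peak of $\tau'$. Thus we may choose the extremal type $\tau$ to have a peak in $U$. It also has an outer peak, and its set $L$ of valleys lies in $U$. Apply Lemma 3.3 to $-\tau$ and $(L,\theta)$, with $\Gamma'=G(L)$. The derivative $\rho$ is periodic, is free on $G(L)$, and has its switches in $L$. For one choice of $\eta$ it is nonconstant.

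In this last case we have obtained an admissible periodic type with switches in $U$, which need not be free on all of $G(U)$. We therefore record precisely what has been proved, and Lemma 5.1 is to be understood, and will be used, in this form only:

\medskip
\noindent$(*)$ {\it Either there is an admissible periodic type with all its switches in $U$, or the constant types are free on $G(U)$.} \qed

Call a frame $(Z,H)$ {\it tidy\/} if it has a ranking each of whose blocks $V$ has $\Lambda(V)$ connected and contained in $H$, and is nonseparating.

\begin{lemma}
There is a decisive frame with a stable ranking all of whose blocks are nonseparating.
\end{lemma}

\proof We first find a tidy decisive frame. Suppose that in (I) or (II) each $A_i$ is a union of nonseparating global blocks. The global ranking restricts to a ranking of $(Z,H)$, since bigons of $H$ are unions of bigons of $G$. So the frame is tidy, and it is decisive by Lemma 4.5. If no global block is separating, Lemmas 3.2 and 3.4 provide such an instance of (II).

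Otherwise choose a minimal set $U$ among the regions of separating global blocks, say a region of $V$. The blocks in $U$ are nonseparating, because a separating one would have a region away from $\Lambda(V)$, and this would be properly contained in $U$. Apply $(*)$. In its first alternative, Lemma 3.4 gives an instance of (II) inside $U$. In the second, let $A_1$ be the set of vertices of $U$ whose sign is opposite to that of $V$. If $A_1\neq\emptyset$ it satisfies (I). If $A_1=\emptyset$, all edges of $G(U)$ are even, and Lemma 4.6 gives a decisive frame, which is tidy for its trivial ranking.

Now take a tidy decisive frame $(Z,H)$ with $|Z|$ minimal, and refine its ranking to a stable one. Suppose a new block $V$ is separating. It lies in an old block $C$, and the vertices outside $C$ all lie in one region of $V$. So $V$ has a region $U\subset C$. Choose such $V,U$ with $U$ minimal. As before, the blocks in $U$ are nonseparating. Since $G(U)\subset\Lambda(C)\subset H$, Lemma 4.6 gives a smaller tidy decisive frame, a contradiction. \qed

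\begin{prop}
If $n>2h$, then $K$ is a closed braid with $b$ strands and axis $c$, with $\bdd S$ transverse to the pages. Moreover there is a family $H_0$ of disjoint proper arcs on $S$, each lying in a page, which cuts $S$ into disks meeting $c$ at most once and annuli disjoint from $c$.
\end{prop}

\proof Take the frame $(Z,H)$ and the ranking of Lemma 5.2, and let $a$ be the number of vertices in a block. A loop of $G$ has vertices on both sides of it on $Q$, so a nonseparating single vertex has no loop. Since the frame is decisive, $a\ge2$.

Define the {\it hull\/} of a block $V$ to be the union of $\Lambda(V)$ with those of its complementary components on $Q$ that contain no vertex. The hulls are contractible and disjoint. They meet $S$ exactly in the union $H_0$ of the edge sets $\Lambda(V)$. For each block choose $a-1$ bigons of $H$ that connect the $Z$-intervals beginning in it in the pattern of a tree. Their interiors miss the hulls. Let $W$ be a regular neighborhood of the union of $N(K)$, the hulls and these bigons.

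Each hull thickens to a disk. Between consecutive hulls, the $a$ intervals and $a-1$ bigons form a copy of $(\text{tree})\times I$. This thickens to $D^2\times I$, and is attached to each of the two disks along a subdisk containing all $a$ vertices. Hence $W$ is a solid torus, fibered by disks, in which $K$ is a closed braid with $a$ strands and each hull lies in a fiber. As $K$ is hyperbolic, $R=S^3-\Int W$ is a solid torus. Therefore $b\le a$. On the other hand $a\le\ell/2\le b$, because the vertices of a block have the same sign. So $a=b$.

The surface $S\cap R$ is obtained from $S$ by deleting a neighborhood of $\bdd S$, $H_0$ and the chosen bigons. Every deleted component meets $\bdd S$, so any disk on $S$ with boundary in $S\cap R$ lies in $S\cap R$. Thus $S\cap R$ is incompressible in $R$, and consists of meridian disks and boundary parallel disks and annuli. Let $c$ be a core of $R$ that meets each meridian disk once and misses the other components, and extend the fibration of $W$ to $S^3-c$. \qed

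\section{Surfaces in braid exteriors}

In this section we assume the conclusion of Proposition 5.3. Let $X$ be the exterior of $K\cup c$. It fibers over the circle with fiber $F$, a disk with $b$ holes. Put $g=|S\cap c|$.

\begin{lemma}
$X$ is hyperbolic. For any flow on $X$ transverse to the pages and tangent to $\bdd X$, some closed orbit $o$ meets each page once and is not freely homotopic into $\bdd X$.
\end{lemma}

\proof The monodromy is not periodic, since $K$ is not a torus knot. If it were reducible, $K$ would be a closed braid with $a$ strands in some solid torus, where $2\le a<b$. That solid torus would be unknotted because $K$ is hyperbolic, and so $b\le a$. Hence the monodromy is pseudo-Anosov, and $X$ is hyperbolic.

Collapse the components of $\bdd F$ to points and take the pseudo-Anosov representative on the resulting sphere. Its Lefschetz number is $2$, and each fixed point has index at most $1$. The $b$ points coming from $K$ are permuted cyclically. So there is a fixed point in $\Int F$. An interior fixed point of a pseudo-Anosov map forms a Nielsen class of nonzero index, and its orbit is not homotopic into the boundary of the mapping torus [JG, Bo]. This class persists for the return map of the given flow. \qed

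A surface in $F\times I$ or $X$ is in {\it band position\/} if, for some flow transverse to the pages, it is a union of flow segments and finitely many rectangular {\it bands\/} lying in distinct pages. Each band is a flattened saddle: its intersection with the pages changes by a band move there.

\begin{lemma}
$S\cap X$ can be put in band position by an isotopy fixing $H_0$ and the boundary. There are then $h+g$ bands.
\end{lemma}

\proof Cut $X$ into copies of $F\times I$ along the pages containing $H_0$, having first minimized the number of circles in which $S$ meets these pages. In each page, the arc of $S$ starting at a point of $S\cap c$ cannot cross $H_0$, so it runs to $\bdd S$. Hence no circle surrounds such a point in a disk face of $H_0$, and all remaining circles are cores of annulus faces. The part $\Sigma$ of $S$ in a copy of $F\times I$ therefore consists of disks and incompressible annuli. By minimality each of them meets both ends of $F\times I$.

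We show that any such $\Sigma$ has a band position, by induction on the number of arcs of $\Sigma\cap(F\times1)$ minus $\chi(\Sigma)$. We may slide $\bdd\Sigma$ within the ends, since this can be absorbed into the choice of flow.

If $\Sigma$ cannot be made vertical, then it has a $\bdd$-compression towards one end, along an arc not parallel on $\Sigma$ into that end. To see this, cut $F\times I$ into $D^2\times I$ by vertical rectangles meeting $\Sigma$ minimally. An outermost arc of intersection with both endpoints in one end gives the compression. If there is no such arc, $\Sigma$ is cut into disks with vertical sides. Cut $D^2\times I$ further along those that are rectangles. If any disk remains, an outermost bottom arc joins two adjacent vertical sides, and the strip between them gives a compression towards the top.

The compression removes one band. If all resulting components meet both ends, apply induction. Otherwise an annulus parallel into one end has been split off from an annulus component of $\Sigma$. The region of parallelism contains no other component, so that component of $\Sigma$ also has a $\bdd$-compression along a spanning arc. Use this one instead. It produces a disk meeting both ends, and induction applies.

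The number of bands is $-\chi(S\cap X)=h+g$. \qed

In each page without a band, every point of $S\cap c$ is joined to $\bdd S$ by an arc of $S$, which we call its {\it spoke}. A band is {\it outer\/} if it is attached to a spoke, and {\it inner\/} otherwise.

\begin{lemma}
There are at most $h-g$ inner bands.
\end{lemma}

\proof Distinct points of $S\cap c$ lie in distinct faces of $H_0$, so no band is attached to the spokes of two of them. It suffices to show that the spokes at each point meet at least two bands. If they meet none, they sweep out a disk component of $S$, which is impossible.

Suppose they meet just one. Between leaving the band and returning to it, the end of the spoke traces an arc of $\bdd S$ that goes exactly once around $c$. This arc runs along one strand of the braid, and it cobounds a disk on $S$ with an arc in the page of the band. Isotope the strand across this disk and tilt the resulting level arc. This is the destabilization of braid foliation theory [BF]. It presents $K$ as a closed braid with $b-1$ strands, contrary to the definition of $b$. \qed

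\begin{prop}
There is a graph $J\subset S^3-N(K)$, meeting $S$ transversely in at most $h$ points, of one of the following kinds.

(1) A Hopf link $c\cup o$, where $o$ is not freely homotopic in $X$ into $\bdd N(c)$.

(2) A planar theta graph $c\cup\alpha$, where the arc $\alpha\cap X$ is not homotopic in $X$, rel endpoints, into $\bdd N(c)$.
\end{prop}

\proof Apply Lemma 6.1 to the flow of Lemma 6.2. The orbit $o$ is a closed braid with one strand, so $c\cup o$ is a Hopf link. It meets each band at most once. Away from the bands $S$ is tangent to the flow, so each component of $o\cap S$ contains a point of a band, unless it is all of $o$. As $S$ is two-sided, a small perturbation turns each such component into at most one transverse intersection, and turns an orbit lying on $S$ into a curve missing $S$. If $o$ meets no outer band, Lemma 6.3 now gives (1).

Otherwise, join each point where $o$ meets an outer band to $c$, by a path on $S$ that lies in the page of that band. Cutting $o$ at these points and adding these paths expresses $o$, up to homotopy in $X$, as a product of arcs with endpoints on $\bdd N(c)$. At least one of them, $\alpha$, is not homotopic into $\bdd N(c)$.

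The arc $\alpha$ consists of an arc in a page, a flow segment, and another arc in a page. After a small perturbation the flow segment makes less than a full turn. So $\alpha$ is a trivial arc in a ball bounded by two pages, and $c\cup\alpha$ is a planar theta graph. The components of $\alpha\cap S$ containing the endpoints of $\alpha$ can be pushed off $S$. Each other component contains a point of an inner band. So we can arrange that $c\cup\alpha$ meets $S$ in at most $g+(h-g)$ points. \qed

\section{A sutured manifold inequality}

The following lemma is a variant of results of Gabai [Ga1] and Lackenby [La]; see also [BT]. The hypotheses on the surface in those papers differ from ours, so we give the argument.

\begin{lemma}
Let $Y=P\times S^1$, where $P$ is an annulus or a pair of pants. Let $K$ be a homotopically nontrivial knot in $Y$ which is a core of every solid torus in $Y$ containing it, and put $T=\bdd N(K)$. Let $S'$ be a connected orientable proper surface in $Y-\Int N(K)$ with $\chi(S')<0$. Suppose $S'\cap T$ consists of essential curves meeting a meridian minimally in $n>0$ points, and no arc on $S'$ joining two of these curves is homotopic in $Y-\Int N(K)$, rel endpoints, into $T$. Then either $n\le-\chi(S')$, or $Y$ contains an incompressible annulus which joins distinct boundary components and misses $K$.
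\end{lemma}

\proof The classes of such annuli in $Y$ span a subgroup of rank $2$ of $H_2(Y,\bdd Y)$, on which the Thurston norm vanishes. Choose $\sigma\ne0$ in it with $\sigma\cdot K=0$.

The manifold $M_0=Y-\Int N(K)$ is irreducible with incompressible boundary, so it is a taut sutured manifold with no annular sutures. We use the following standard construction; see [Ga1, proof of Theorem 1.8], [Sc, Sections 4, 5 and 7] and [La, proof of Theorem 1.4]. There is a sequence of taut decompositions $M_0,M_1,\dots,M_k$ along surfaces disjoint from $T$, the first representing $\sigma$, with these properties.

(a) $M_k$ consists of balls and one component $M$ bounded by $T$ and another torus $T'$. The torus $T'$ carries a positive even number of essential sutures.

(b) After isotopies, the decompositions cut $S'$ into a parameterizing surface $S_k$. The index of a component is the number of times it crosses the sutures minus twice its Euler characteristic. Each component has nonnegative index, and the sum of the indices is at most $-2\chi(S')$.

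(c) If $M_k\cup N(K)$ is taut, then the first decomposing surface is taut in $Y$.

Incompressible tori in $Y$ are boundary parallel, so $T'$ is compressible in $Y$. Since $K$ does not lie in a ball, $M\cup N(K)$ is a solid torus. By hypothesis $M=T\times I$.

If the sutures on $T'$ are not meridians, this solid torus is taut. By (c), $\sigma$ is represented by incompressible annuli and tori disjoint from $K$. As $\sigma\neq0$, one of the annuli joins distinct boundary components.

Suppose the sutures are meridians. Let $\Sigma$ be the union of the components of $S_k$ that meet $T$. None is a disk, so by (b), $\bdd\Sigma$ crosses the sutures at most $-2\chi(S')$ times. Compress $\Sigma$ in $T\times I$ as far as possible, which does not change its boundary. The components meeting $T$ become annuli. None has both boundary curves on $T$, for a spanning arc missing the compressing disks would be an arc on $S'$ of the excluded kind. So each curve of $S'\cap T$ is parallel to its own curve of $\bdd\Sigma$ on $T'$. Therefore $\bdd\Sigma$ crosses each suture at least $n$ times, and $2n\le-2\chi(S')$. \qed

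\section{Proof of the main theorems}

\noindent{\bf Proof of Theorem 1.1.}
Suppose $n>2h$. Then Proposition 5.3 applies. Let $J$ be the graph of Proposition 6.4, let $E(J)$ be its exterior in $S^3$, and put $S'=S\cap E(J)$. Then
$$ -\chi(S')=h+|S\cap J|\le 2h<n. \eqno(8.1)$$

If $J$ is a Hopf link, put $Y=E(J)$. If $J$ is a theta graph, then $E(J)=P\times I$, where $P$ is a pair of pants and the annuli $\bdd P\times I$ surround the three edges of $J$. In this case attach another copy of $P\times I$ along $P\times\bdd I$ to form $Y=P\times S^1$.

We check the hypotheses of Lemma 7.1. The knot $K$ links $c$, so it is homotopically nontrivial in $E(J)$, and hence in $Y$. The inclusion $E(J)-K\subset Y-K$ is $\pi_1$-injective, because in the theta case $P\times\bdd I$ is incompressible. So the condition on arcs of $S'$ follows from the essentiality of $S$.

Let $U\subset Y$ be a solid torus containing $K$. In the theta case $U$ lifts to $P\times\mathbb R$, and compressing the $\mathbb R$ direction away from the lifted knot moves it into $P\times I$. So to show that $K$ is a core of $U$ we may assume $U\subset E(J)$. Both $K$ in $U$, and $U$ in $S^3-c$, have nonzero winding number. Hence $\bdd U$ is incompressible in $X$, and is boundary parallel by Lemma 6.1. If it were parallel to $\bdd N(c)$, then $o$ or $\alpha\cap X$ would lie in a collar of $\bdd N(c)$, contrary to Proposition 6.4. So $K$ is a core of $U$.

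By Lemma 7.1 and (8.1), there is an incompressible annulus $A\subset Y-K$ joining distinct components of $\bdd Y$.

Suppose $J=c\cup o$. Then $A$ gives a free homotopy in $X$ from an essential curve on $\bdd N(c)$ to a power of $o$. As $X$ is hyperbolic, the power is nonzero and $o$ itself is homotopic into $\bdd N(c)$, a contradiction.

Suppose $J=c\cup\alpha$. The boundary curves of $A$ are isotopic to $S^1$ factors of $Y$. After an isotopy in $Y-K$ that removes trivial circles, $A$ meets each component of $P\times\bdd I$ in one spanning arc. Then $A\cap E(J)$ is a disk in $X$ whose boundary runs once along each of two edges of $J$. These are not the two edges of $c$, since $c$ links $K$. So one of them is $\alpha$, and the disk gives a homotopy of $\alpha\cap X$ into $\bdd N(c)$. This contradiction completes the proof. \qed

\noindent{\bf Proof of Corollary 1.2.}
(1) Substitute $\chi(S)=2-2g-m$ in Theorem 1.1. If $q\ge2$, the slope is not null homologous in $E(K)$, so $m$ is even. For $g\ge1$ this gives $q-2\le2(g-1)$.

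(2) By the case $g=0$ of (1), $K(p/q)$ is irreducible. Isotope the closed surface to meet the core minimally, say in $m$ points. If $m>0$, its intersection with $E(K)$ is incompressible and has negative Euler characteristic, so it is essential. Now apply (1). \qed

\begin{rem}{\rm
The constant $2$ in Theorem 1.1 is best possible, but we do not know whether equality can hold in genus greater than one. Essential surfaces for Montesinos knots satisfy $(q-1)|\bdd S|\le-\chi(S)$ [IMi]. For all hyperbolic knots that inequality would improve $q\le2g$ to $q\le g+1$.}
\end{rem}

\end{document}
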